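\documentclass[reqno,a4paper,12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage{enumerate}
\usepackage{hyperref}

\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\N{\mathbb{N}}
\def\D{\mathcal{D}}
\def\A{\mathcal{A}}
\def\B{\mathcal{B}}
\def\dH{\dim_{\mathcal{H}}}
\renewcommand\leq{\leqslant}
\renewcommand\geq{\geqslant}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\DeclareMathOperator*{\avg}{avg}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\begin{document}

\title[Pinned distances with one regular set]{Pinned distances between a regular set and an arbitrary set}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E,F\subset\R^d$, $d\geq2$, be Borel sets. Assume that one of them has the same Hausdorff and packing dimension; the other may be arbitrary. We show that if $\dH E>d/2$ and $\dH E+\dH F>d$, then $\Delta_y(E)=\{|x-y|:x\in E\}$ has positive Lebesgue measure for some $y\in F$. Below this threshold we obtain the optimal lower bound on $\sup_{y\in F}\dH\Delta_y(E)$ whenever $0<\dH F\leq\dH E$. In the plane the bound is
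$$\min\Big\{1,\ \dH E,\ \frac{\dH E+\dH F}{2}\Big\}.$$
The positive measure statement for $d=2$ and regular $F$ is due to Liu. We also show that his threshold cannot be lowered.
\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

\subsection{The pinned distance problem}

For $E\subset\R^d$, $d\geq2$, and $y\in\R^d$, write
$$\Delta_y(E):=\{|x-y|:x\in E\}.$$
The distance conjecture, which originates in Falconer's paper \cite{Fal85}, asserts that $\bigcup_{y\in E}\Delta_y(E)$ has positive Lebesgue measure when $\dH E>d/2$. A proof was released by OpenAI \cite{OAI26} in 2026; see \cite{BIY26,ILLLR26} for accounts of it. The pinned problem, which goes back to Peres and Schlag \cite{PS00}, asks for a single $y\in E$ with $|\Delta_y(E)|>0$. The best thresholds for it that we know in the literature are $5/4$ in the plane, by Guth, Iosevich, Ou and Wang \cite{GIOW20}, and $\frac d2+\frac14-\frac1{8d+4}$ for $d\geq3$, by Du, Ou, Ren and Zhang \cite{DORZ23}.

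Call a set \emph{regular} if its Hausdorff and packing dimensions agree. Following work of Orponen \cite{Orp17}, Shmerkin \cite{Shm19} and Keleti--Shmerkin \cite{KS19} in the plane, Shmerkin and Wang \cite{SW25} proved that $\sup_{y\in E}\dH\Delta_y(E)=1$ for regular $E$ of dimension greater than $d/2$.

One can instead take the pins from a second set $F$, and ask for regularity of $F$ only. In the plane, Fiedler and Stull \cite{FS24} showed that $\sup_{y\in F}\dH\Delta_y(E)=\min\{1,\dH E\}$ if $F$ is regular and $\dH F>\dH E$. Liu \cite{Liu26} then reached positive measure. For planar Borel sets with $F$ regular, he proved
\begin{equation}\label{Liu}
\dH E>1,\ \ \dH E+\dH F>2\implies|\Delta_y(E)|>0\text{ for some }y\in F.
\end{equation}
Gan, Liu and Wu \cite{GLW26} developed his method for a single planar set, under conditions involving both of its dimensions.

We extend \eqref{Liu} in three ways. The ambient dimension is arbitrary, either of the two sets may be the regular one, and the range below the threshold is covered. Put
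\begin{equation}\label{def-u}
u_d(s,t):=\min\Big\{1,\ \frac{s+t-d+2}{2},\ s+\lceil t\rceil-d+1\Big\}.
\end{equation}

\begin{thm}\label{thm-main}
Let $d\geq2$ and let $E,F\subset\R^d$ be Borel sets of positive Hausdorff dimension, at least one of which is regular. Set $s=\dH E$ and $t=\min\{\dH E,\dH F\}$.
\begin{enumerate}[\rm(i)]
\item If $s+t>d$, then $|\Delta_y(E)|>0$ for some $y\in F$.
\item In all cases, $\sup_{y\in F}\dH\Delta_y(E)\geq u_d(s,t)$.
\end{enumerate}
\end{thm}

The condition in (i) says that $\dH E>d/2$ and $\dH E+\dH F>d$. The function $u_d$ is the one that governs orthogonal projections of an $s$-dimensional set onto a $t$-dimensional family of lines \cite{RW23,CCLLMS24}. So, when one set is regular and $\dH F\leq\dH E$, pinned distances obey the same bounds as linear projections. Neither part of the theorem can be improved in this range.

\begin{thm}\label{thm-sharp}
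Let $d\geq2$, $0<t\leq s$ and $s+t\leq d$. There is a compact regular set $E\subset\R^d$ of dimension $s$ with the following properties.
\begin{enumerate}[\rm(i)]
\item $|\Delta_y(E)|=0$ for all $y$ in a compact regular set of dimension $t$.
\item $\dH\Delta_y(E)\leq\max\{u_d(s,t),0\}$ for all $y$ in a compact set of Hausdorff dimension $t$.
\end{enumerate}
\end{thm}

For compact $E$, the pins with $|\Delta_y(E)|=0$ form a $G_\delta$ set. Taking this set as $F$, we get the sharp estimate
$$\dH\{y\in\R^d:|\Delta_y(E)|=0\}\leq d-\dH E$$
for every compact regular $E$ of dimension greater than $d/2$.

The proofs tolerate a small gap between the two dimensions. In particular, the conclusion of Theorem \ref{thm-main}(i) holds with no regularity assumption if
\begin{equation}\label{gap}
\dim_PE-\dH E<s+\min\{t,d-1\}-d.
\end{equation}
For $E=F\subset\R^2$ and $s>1$ this reads $\dim_PE<2\dH E-1$, the condition under which Keleti and Shmerkin \cite{KS19} obtained full dimension. It includes pairs of dimensions, such as $(1.1,1.15)$, that lie outside the range of \cite{GLW26}.

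We have not been able to remove regularity altogether, which would prove the pinned conjecture. Nor do we claim that Theorem \ref{thm-main} is optimal when $d\geq3$, $\dH E\leq d/2$ and $\dH F>\dH E$. Note also that the pin set in Theorem \ref{thm-sharp}(ii) need not be regular.

\subsection{Two multi-scale estimates}

When $E$ is regular, we linearize the distance on small cubes of $E$, as in \cite{KS19,SW25}. The harder case is that of regular $F$, since then a given scale of $E$ may carry no information. The distances to a $2^{-a}$-cube of $E$, measured with accuracy $2^{-b}$, depend up to translation only on the $2^{a-b}$-cube containing the pin. Hence each scale of $E$ can be matched with a dual scale of $F$, and regularity makes every scale of $F$ usable.

For part (i) we carry this out by Liu's $L^2$ ball inflation \cite{Liu26}, which gives a multi-scale Mizohata--Takeuchi-type estimate (Proposition \ref{prop-MT}). We use many steps of one small ratio and work with the dual operator. The good pins can then be chosen once, before the iteration, and no wave packets are needed.

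For part (ii) we record the mass of the intersection of a $2^{-aN}$-cube with a spherical shell of thickness $2^{-bN}$ as $2^{-H(a,b)N}$. As $N\to\infty$ the function $H$ becomes Lipschitz, and we prove that
\begin{equation}\label{PDI}
\partial_bH\geq u_d(\partial_aH+\partial_bH,\sigma)\quad\text{almost everywhere},
\end{equation}
where $\sigma$ is slightly less than $t$. Integrating \eqref{PDI} loses nothing, however irregular $E$ is. Limits of multi-parameter branching functions were used earlier by Cohen, Pohoata and Zakharov \cite{CPZ25}. Sets of directions that branch at every scale are exploited for orthogonal projections in \cite{OS26,CSWZ26}.

We rely on two deep results: the radial projection theorem of Ren \cite{Ren23}, which extends that of Orponen, Shmerkin and Wang \cite{OSW24}, and the Furstenberg set estimate of Ren and Wang \cite{RW23}. The second is needed only for part (ii).

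\subsection*{Notation}
We write $X\lesssim Y$ or $X=O(Y)$ if $|X|\leq CY$. The constant may depend on the dimension, the measures and the fixed exponents, but never on the scale. Logarithms are to base $2$, and $e(u):=e^{2\pi iu}$.

$\D_n$ is the family of half-open dyadic cubes of side $2^{-n}$. The cube containing $x$ is $Q_n(x)$, and its center is $[x]_n$. The $r$-covering number of $E$ is $N(E,r)$.

The line through $x$ and $y$ is $l_{x,y}$, and $l^{(r)}$ is the $r$-neighborhood of a line $l$. For a set $G$ of pairs, $G_y:=\{x:(x,y)\in G\}$.

We use the squared distance $\Phi(x,y)=\Phi^y(x):=|x-y|^2$. For $z\in\R^d$ and $c\in\R^{d-1}$, put $\pi_c(z):=z\cdot(1,c)$.

\subsection*{Organization}
Section \ref{sec-prelim} fixes the setting and states the results we quote. Section \ref{sec-good} selects the good pairs of points. Lebesgue measure is treated in Section \ref{sec-L2} and Hausdorff dimension in Section \ref{sec-dim}. Theorems \ref{thm-main} and \ref{thm-sharp} are proved in Section \ref{sec-proof}.

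\section{Preliminaries}\label{sec-prelim}

A compactly supported probability measure $\lambda$ is \emph{Frostman of dimension $\gamma$} if $\lambda(B(x,r))\lesssim r^\gamma$ for all $x$ and $r$. We call it \emph{$\delta$-regular} if, for some such $\gamma$, also
$$N(\supp\lambda,r)\lesssim r^{-\gamma-\delta},\qquad0<r<1.$$
This $\gamma$ can be replaced by any larger Frostman exponent of $\lambda$. Both properties pass to normalized restrictions. By Frostman's lemma and the definition of packing dimension (see \cite{Mat95}), a regular Borel set of positive dimension carries a $\delta$-regular measure for every $\delta>0$, with $\gamma$ as close to the dimension of the set as we wish.

If $\lambda$ is $\delta$-regular, then for $\lambda$-a.e.\ $y$ and all large $N$,
\begin{equation}\label{lower-mass}
\lambda(Q_q(y))\geq N^{-3}2^{-(\gamma+\delta)q},\qquad0\leq q\leq N.
\end{equation}
Indeed, the cubes violating \eqref{lower-mass} have total mass $O(N^{-2})$, which is summable.

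In Sections \ref{sec-good}--\ref{sec-dim} we fix $d\geq2$, a non-integer $\sigma\in(0,d-1)$ and $s>\sigma$. A pair $(\mu,\nu)$ of probability measures with compact supports in $[0,1)^d$ is \emph{admissible} if
\begin{itemize}
\item the first coordinate of $x-y$ is at least $1/2$ on $\supp\mu\times\supp\nu$;
\item $\mu$ is Frostman of dimension $s$, and $\nu$ is Frostman of some dimension greater than $\sigma$;
\item no hyperplane has positive measure for both $\mu$ and $\nu$.
\end{itemize}

\begin{thm}[Ren]\label{thm-Ren}
Let $k=\lceil\sigma\rceil$. Suppose that $\mu,\nu$ are Frostman of dimension greater than $\sigma$, that their supports lie in $[0,1]^d$ at distance at least $1/2$, and that both vanish on every affine $k$-plane. Then there is a set $G$ with $\mu\times\nu(G)>0$ such that
\begin{equation}\label{thin}
\mu(G_y\cap l^{(r)})\lesssim r^\sigma\quad\text{for all $y$, all lines $l\ni y$ and all $r>0$.}
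\end{equation}
\end{thm}

This is a special case of \cite[Theorem 1.13]{Ren23}. That theorem gives \eqref{thin} after removing a set of pairs of measure $O(K^{-\eta})$, together with the pairs lying in the $r_0$-neighborhood of a $k$-plane of mass at least $K^{-1}$. Take $K$ large and then $r_0$ small. By compactness there are then no such neighborhoods.

A family $\mathcal P$ of dyadic $\rho$-cubes is a \emph{$(\rho,S,C)$-set} if every ball of radius $r\geq\rho$ meets at most $Cr^S\#\mathcal P$ of them. A \emph{$\rho$-tube} in the plane is the union of the lines $\{z:\pi_c(z)=v\}$ with $(c,v)$ in a dyadic $\rho$-square. We identify the tube with this square, and consider only bounded slopes $c$.

\begin{thm}[{Ren--Wang \cite[Theorem 4.1]{RW23}}]\label{thm-RW}
Given $S\in(0,2]$, $\tau\in(0,1]$ and $\epsilon>0$, there is $\eta>0$ such that the following holds for small $\rho$. Let $\mathcal P$ be a nonempty $(\rho,S,\rho^{-\eta})$-set of squares in $[0,1]^2$. For each $p\in\mathcal P$ let $\mathcal T(p)$ be a $(\rho,\tau,\rho^{-\eta})$-set of $M$ tubes meeting $p$. Then
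$$\#\bigcup_{p\in\mathcal P}\mathcal T(p)\gtrsim\rho^{-\min\{1,\frac{S+\tau}2,S\}+\epsilon}M.$$
\end{thm}

Finally, for a random variable $X$ with finitely many values, the \emph{information} $I(X\mid Y)$ is the random variable obtained by evaluating $-\log\mathbb P(X=\cdot\mid Y)$ at $X$. It satisfies the chain rule. For $\lambda>0$ we have
\begin{equation}\label{info-1}
\mathbb P\big(I(X\mid Y,Z)>I(X\mid Y)+\lambda\big)\leq2^{-\lambda},
\end{equation}
and, if $X$ takes at most $M$ values on each level set of $Y$,
\begin{equation}\label{info-2}
\mathbb P\big(I(X\mid Y)>\log M+\lambda\big)\leq2^{-\lambda}.
\end{equation}
Both follow from Markov's inequality, because $2^{I(X\mid Y,Z)-I(X\mid Y)}$ has mean at most $1$ and $2^{I(X\mid Y)}$ has mean at most $M$.

\section{A multi-scale selection of good pairs}\label{sec-good}

In this section and the next, $(\mu,\nu)$ is admissible, and all pairs $(x,y)$ lie in $\supp\mu\times\supp\nu$.

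\subsection{Long tubes}

\begin{lem}\label{lem-long}
There is a compact set $G$ with $\mu\times\nu(G)>0$ such that
$$\mu(l_{x,y}^{(r)})\lesssim r^\sigma\quad\text{for all }(x,y)\in G,\ r>0.$$
The same holds, for another set $G$, with $\nu(l_{x,y}^{(r)})$ on the left.
\end{lem}

\begin{proof}
We use only that both Frostman exponents exceed $\sigma$, so the two claims are symmetric. By inner regularity it is enough to show that
\begin{equation}\label{sup-finite}
\sup_{r>0}r^{-\sigma}\mu(l_{x,y}^{(r)})<\infty
\end{equation}
on a set of pairs of positive measure.

Suppose first that $\nu(V)>0$ for a hyperplane $V$. Then $\mu(V)=0$, so $X=\{x:\dist(x,V)\geq c_0\}$ has positive $\mu$-measure for some $c_0>0$. For $x\in X$, the direction of $l_{x,y}$ is a bi-Lipschitz function of $y\in V\cap[0,1]^d$. Hence, for $x'\neq x$, those $y$ with $\dist(x',l_{x,y})\leq r$ form a set of diameter $O(r/|x-x'|)$. It follows that
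$$\int_X\int_V\int\frac{d\mu(x')\,d\nu(y)\,d\mu(x)}{\dist(x',l_{x,y})^{\sigma}}\lesssim\iint\frac{d\mu(x')\,d\mu(x)}{|x-x'|^{\sigma}}<\infty.$$
So \eqref{sup-finite} holds almost everywhere on $X\times V$.

Now suppose that $\nu$ vanishes on hyperplanes. We claim that \eqref{thin} holds for some $G$ of positive measure. If $\mu$ also vanishes on hyperplanes, this is Theorem \ref{thm-Ren}. If $\mu(V)>0$, take $G=V\times\{y:\dist(y,V)\geq c_0\}$. For a line $l$ through such a point $y$, the set $l^{(r)}\cap V\cap[0,1]^d$ has diameter $O(r)$, which proves the claim.

Fix $y$, and let $\lambda'\leq\lambda$ be the images of $\mu|_{G_y}$ and $\mu$ under $x\mapsto\frac{x-y}{|x-y|}$. By \eqref{thin}, $\lambda'(B(\omega,r))\lesssim r^\sigma$. By the Besicovitch differentiation theorem, $\lambda'(B(\omega,r))/\lambda(B(\omega,r))$ has a positive limit for $\lambda'$-a.e.\ $\omega$. This gives \eqref{sup-finite} almost everywhere on $G$.
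\end{proof}

\subsection{Short tubes}

As in \cite{Liu26}, control of long tubes for $\mu$ gives control of short tubes for a regular $\nu$. Put
$$T^N_{p,q}(x,y):=B(y,N2^{-q})\cap l_{x,y}^{(N2^{-p})}.$$
The factor $N$ serves only to absorb constants.

\begin{lem}\label{lem-short}
Suppose $\nu$ is $\delta$-regular. There are $N_0$ and a compact set $G$ with $\mu\times\nu(G)>0$ such that
$$\nu(T^N_{p,q}(x,y))\leq2^{2\delta N}\,2^{-\sigma(p-q)}\,\nu(Q_q(y))$$
for all $(x,y)\in G$, $N\geq N_0$ and integers $0\leq q\leq p\leq N$.
\end{lem}

\begin{proof}
Let $G'$ be the first set in Lemma \ref{lem-long}, and let $\gamma>\sigma$ be the exponent in the definition of $\delta$-regularity. Fix $y'\neq y$. All lines $l_{x,y}$ that pass within $r$ of $y'$ make an angle $O(r/|y-y'|)$ with each other. So the corresponding $x\in G'_y$ have $\mu$-measure $O((r/|y-y'|)^\sigma)$. By Fubini's theorem,
$$\int_{G'_y}\nu(T^N_{p,q}(x,y))\,d\mu(x)\lesssim\int_{B(y,N2^{-q})}\Big(\frac{N2^{-p}}{|y-y'|}\Big)^\sigma d\nu(y')\lesssim N^d2^{-\sigma(p-q)}2^{-\gamma q}.$$
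There are $O(N^2)$ choices of $(p,q)$. By Markov's inequality and Borel--Cantelli, for a.e.\ $(x,y)\in G'$ and all large $N$, each of these tubes has mass at most $N^{d+4}2^{-\sigma(p-q)}2^{-\gamma q}$. Combine this with \eqref{lower-mass}, and pass to a compact subset of positive measure on which one $N_0$ works.
\end{proof}

\subsection{A criterion for positive measure}

The complement of $G$ need not be small, so it cannot be treated as an error term. We instead approximate $G$ from outside by unions of products. A similar device occurs in the proof of the unpinned conjecture; see \cite{ILLLR26}.

Fix a Schwartz function $\phi$ on $\R$ such that $\widehat\phi$ equals $1$ on $[-1,1]$ and is supported in $[-2,2]$. Let $\phi_N=2^N\phi(2^N\cdot)$ and $\psi_N=\phi_N-\phi_{N-1}$. For a compact set $G$ of pairs and a cube $Q$, let
$$F_Q:=\{y:G_y\cap Q\neq\emptyset\}.$$

\begin{lem}\label{lem-criterion}
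Suppose $\mu\times\nu(G)>0$, and for some nondecreasing sequence $(\kappa_N)$ the numbers
$$\Sigma_N:=\sum_{Q\in\D_{\kappa_N}}\int_{F_Q}\|\psi_N*\Phi^y_*(\mu|_Q)\|_{L^1(\R)}\,d\nu(y)$$
are summable. Then $|\Delta_y(\supp\mu)|>0$ for a set of $y$ of positive $\nu$-measure.
\end{lem}

\begin{proof}
Let $X_N^y$ be the union of the cubes of $\D_{\kappa_N}$ that meet $G_y$. These sets decrease to a set $X^y\supset G_y$. The functions $f_N^y=\phi_N*\Phi^y_*(\mu|_{X_N^y})$ satisfy
$$\|f_N^y-f_{N-1}^y\|_1\leq\|\psi_N*\Phi^y_*(\mu|_{X_N^y})\|_1+\|\phi\|_1\,\mu(X_{N-1}^y\setminus X_N^y).$$
The right side is summable for $\nu$-a.e.\ $y$. So $f_N^y$ converges in $L^1$, and its distributional limit $\Phi^y_*(\mu|_{X^y})$ is absolutely continuous. This measure is nonzero whenever $\mu(G_y)>0$.
\end{proof}

\section{Multi-scale Mizohata--Takeuchi-type estimates}\label{sec-L2}

Throughout this section $R=2^N$, with $N$ large.

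\subsection{$L^2$ ball inflation}

Fix an integer $n\geq4$, on which constants may depend. Let $\kappa=\lfloor N/n\rfloor$ and $K=2^\kappa$. Let $Q\in\D_\kappa$ be a cube with center $x_Q$ that meets $\supp\mu$, and let $Y\subset\supp\nu$ be a Borel set. Denote by $\B_j$ the family of $B\in\D_{j\kappa}$ with $\nu(B\cap Y)>0$, and choose a point $y_B\in B\cap Y$ in each of them. The \emph{children} of $B\in\B_j$ are the cubes of $\B_{j+1}$ contained in $B$.

\begin{prop}\label{prop-MT}
Suppose that for each $1\leq j\leq n-2$, each $B\in\B_j$ and each line $l$ parallel to $x_Q-y_B$, the children $B'$ of $B$ with $\dist(y_{B'},l)\leq K^{-j-1}$ have total $\nu$-measure at most $\lambda_j\nu(B)$. Then
$$\int_Y\|\psi_N*\Phi^y_*(\mu|_Q)\|_1\,d\nu(y)\lesssim K\Big(R^{d-s}\prod_{j=1}^{n-2}\lambda_j\Big)^{1/2}.$$
\end{prop}

\begin{proof}
{\bf Step 1: duality.} Let $\A$ be the class of Borel functions $a(u,y)$ on $\R\times Y$ that are smooth in $u$ and satisfy
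$$|\partial_u^ma|\leq(2\pi R/K)^m\quad\text{for all }m\geq0.$$
Split $\psi_N$ into $O(K)$ functions of $L^1$ norm $O(1)$, each with spectrum in an interval of length $2R/K$. By duality and Bernstein's inequality, the contribution of each piece is at most a constant times
\begin{equation}\label{dual}
\sum_{B\in\B_1}\nu(B)\int_Q|U_Ba|\,d\mu
\end{equation}
for some $a\in\A$ and some $\xi$ with $R/4\leq|\xi|\leq4R$, where
$$U_Ba(x):=\frac1{\nu(B)}\int_{B\cap Y}e(\xi\Phi(x,y))\,a(\Phi(x,y),y)\,d\nu(y).$$
Fix $\xi$. Let $\Omega_j=B(x_Q,C_0j/K)$ with $C_0$ a large constant, and put
$$\Lambda_j:=\max_{B\in\B_j}\sup_{a\in\A}\int_{\Omega_j}|U_Ba|^2\,dx.$$
Since $|U_Ba|\leq1$, we have $\Lambda_{n-1}\lesssim1$.

\medskip
{\bf Step 2: separation of variables.} Say that a function $\theta(\omega,y)$ \emph{splits} if it is a sum of $O(1)$ products $f(\omega)g(y)$ of real Borel functions of size $O(1)$. If $\theta_1,\theta_2$ split and $a\in\A$, then
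\begin{equation}\label{split}
e(\theta_1)\,a\big(u+\tfrac KR\theta_2,y\big)=\sum_\alpha c_\alpha(\omega)a_\alpha(u,y),\qquad a_\alpha\in\A,\quad\sum_\alpha\sup|c_\alpha|\lesssim1.
\end{equation}
To see this, expand both factors in Taylor series. The class $\A$ is preserved by $\frac K{2\pi R}\partial_u$ and by multiplication by functions of $y$ bounded by $1$, and the factorials make the coefficients summable.

If $|x-x'|\leq1/R$, then $R(\Phi(x,y)-\Phi(x',y))=R(x-x')\cdot(x+x'-2y)$ splits, with $\omega=(x,x')$. So \eqref{split} gives $U_Ba(x)=\sum_\alpha c_\alpha(x,x')U_Ba_\alpha(x')$. Average over $x'\in B(x,1/R)$, and use Cauchy--Schwarz and the Frostman condition on $\mu$. We get
\begin{equation}\label{to-Lebesgue}
\int_Q|U_Ba|\,d\mu\lesssim(R^{d-s}\Lambda_1)^{1/2},\qquad B\in\B_1.
\end{equation}
In view of \eqref{dual} and \eqref{to-Lebesgue}, it remains to prove that $\Lambda_j\lesssim\lambda_j\Lambda_{j+1}$ for $1\leq j\leq n-2$.

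\medskip
{\bf Step 3: averaging over rotations.} Fix $B\in\B_j$ and $a\in\A$. Put $w=x_Q-y_B$ and $h=K^{j+1}/R\leq1/K$. For $v\in w^\perp$ with $|v|\leq h$, define a rotation about $y_B$ by
$$O_vx=y_B+\exp(A_v)(x-y_B),\qquad A_vz=\frac{(z\cdot w)v-(z\cdot v)w}{|w|^2}.$$
Since $A_vw=v$, we have
$$O_vx=x+v+O(h/K)\quad\text{for }x\in\Omega_{j+1}.$$
Also $\Omega_j\subset O_v\Omega_{j+1}$ if $C_0$ is large.

Let $x\in\Omega_{j+1}$, and let $y$ lie in a child $B'$ of $B$. As $O_v$ preserves the distance to $y_B$,
$$\Phi(O_vx,y)-\Phi(x,y)=-2(O_vx-x)\cdot(y-y_B).$$
This is $K/R$ times a function that splits, with $\omega=(x,v)$. It also equals
$$-2v\cdot(y_{B'}-y_B)-2v\cdot(y-y_{B'})-2(O_vx-x-v)\cdot(y-y_B),$$
and the last two terms are $1/R$ times functions that split. Write $m_{B'}=\nu(B')/\nu(B)$. Then \eqref{split} yields
\begin{equation}\label{expansion}
U_Ba(O_vx)=\sum_\alpha c_\alpha(x,v)\sum_{B'}m_{B'}\,e(-2\xi v\cdot(y_{B'}-y_B))\,U_{B'}a_\alpha(x),
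\end{equation}
with $a_\alpha\in\A$ independent of $x$ and $v$.

Let $\Pi$ be the orthogonal projection onto $w^\perp$. Majorize the disc $\{v\in w^\perp:|v|\leq h\}$ by a smooth bump function. For any complex numbers $b_{B'}$ we obtain
\begin{align*}
\avg_v\Big|\sum_{B'}m_{B'}b_{B'}e(-2\xi v\cdot y_{B'})\Big|^2&\lesssim\sum_{B',B''}\frac{m_{B'}m_{B''}|b_{B'}||b_{B''}|}{(1+K^{j+1}|\Pi(y_{B'}-y_{B''})|)^{d}}\\
&\lesssim\lambda_j\sum_{B'}m_{B'}|b_{B'}|^2.
\end{align*}
The last step is Schur's test together with the hypothesis. Apply this to \eqref{expansion}, and use Minkowski's inequality in $\alpha$. Since rotations preserve Lebesgue measure and $\sum m_{B'}\leq1$,
$$\int_{\Omega_j}|U_Ba|^2\leq\avg_v\int_{\Omega_{j+1}}|U_Ba(O_vx)|^2\,dx\lesssim\lambda_j\Lambda_{j+1}.$$
This completes the proof.
\end{proof}

\subsection{Positive measure when $\nu$ is regular}

\begin{prop}\label{prop-nu}
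If $s+\sigma>d$, there is $\delta=\delta(d,s,\sigma)>0$ with the following property. If $\nu$ is $\delta$-regular, then $|\Delta_y(\supp\mu)|>0$ for some $y\in\supp\nu$.
\end{prop}

\begin{proof}
Take $G$ from Lemma \ref{lem-short}. We check that Proposition \ref{prop-MT} applies with $Y=F_Q$ and $\lambda_j=R^{2\delta}K^{-\sigma}$.

Let $B\in\B_j$, and let $l$ be parallel to $x_Q-y_B$. Suppose $y=y_{B'}$ is within $K^{-j-1}$ of $l$ for some child $B'$. Choose $x\in Q$ with $(x,y)\in G$. Since $j\geq1$, the angle between $l$ and $l_{x,y}$ is $O(1/K)$. So every child counted in the hypothesis lies in $T^N_{(j+1)\kappa,j\kappa}(x,y)$. By Lemma \ref{lem-short} this tube has mass at most $\lambda_j\nu(B)$.

There are at most $K^d$ cubes $Q$. With $\kappa_N=\lfloor N/n\rfloor$ we conclude that
$$\Sigma_N^2\lesssim K^{2d+2}R^{d-s}(R^{2\delta}K^{-\sigma})^{n-2}\lesssim R^{\,d-s-\sigma+4d/n+2n\delta}.$$
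The exponent is negative if $n$ is large and then $\delta$ is small. Now apply Lemma \ref{lem-criterion}.
\end{proof}

\subsection{Positive measure when $\mu$ is regular}

Here one scale is enough. On each small cube we use Falconer's argument for exceptional projections \cite{Fal82}.

\begin{prop}\label{prop-mu}
If $\mu$ is $\delta$-regular and $s+\sigma>d+\delta$, then $|\Delta_y(\supp\mu)|>0$ for some $y\in\supp\nu$.
\end{prop}

\begin{proof}
After increasing $s$ if necessary, we have $N(\supp\mu,r)\lesssim r^{-s-\delta}$. Choose $\theta<1/2$ with $\theta(s+\sigma-d)>(1-\theta)\delta$. Let $\kappa_N=\lceil(1-\theta)N\rceil$, $L=2^{\kappa_N}$ and $K=R/L$. Let $G$ be the second set in Lemma \ref{lem-long}.

Fix $Q\in\D_{\kappa_N}$ meeting $\supp\mu$. On $Q$ the function $\Phi^y$ differs from its linearization at $x_Q$ by $O(L^{-2})$. The linearization maps $Q$ into an interval of length $O(1/L)$, and $\int_{|u|>1/L}|\psi_N|\lesssim1/K$. By Cauchy--Schwarz and Plancherel,
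\begin{multline}\label{linearize}
\|\psi_N*\Phi^y_*(\mu|_Q)\|_1\lesssim\Big(\frac R{L^2}+\frac1K\Big)\mu(Q)\\
+\Big(\frac1L\int_{R/2\leq|\xi|\leq2R}|\widehat{\mu|_Q}(2\xi(x_Q-y))|^2d\xi\Big)^{1/2}.
\end{multline}

Let $m$ be the image of $d\xi\,d\nu|_{F_Q}(y)$, for this range of $\xi$, under $(\xi,y)\mapsto2\xi(x_Q-y)$. It is supported in $B(0,O(R))$, and it gives mass $O(LK^{-\sigma})$ to each $L$-ball. Indeed, suppose $y\in F_Q$ contributes to the ball, and choose $x\in Q$ with $(x,y)\in G$. Then all contributing pins lie in $l_{x,y}^{(O(1/K))}$, and each contributes for a set of $\xi$ of length $O(L)$.

By the uncertainty principle, $|\widehat{\mu|_Q}|^2\lesssim|\widehat{\mu|_Q}|^2*L^{-d}(1+|\cdot|/L)^{-4d}$. Therefore
$$\int|\widehat{\mu|_Q}|^2dm\lesssim L^{1-d}K^{-\sigma}\int\frac{|\widehat{\mu|_Q}(\zeta)|^2\,d\zeta}{(1+|\zeta|/R)^{2d}}\lesssim L^{1-d}K^{-\sigma}R^{d-s}\mu(Q).$$
The last step uses $\int_{|\zeta|\leq r}|\widehat{\mu|_Q}|^2\lesssim r^{d-s}\mu(Q)$, a consequence of the Frostman condition. Integrate \eqref{linearize} over $F_Q$ and sum over the $O(L^{s+\delta})$ cubes. By Cauchy--Schwarz,
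$$\Sigma_N\lesssim\frac R{L^2}+\frac1K+\big(K^{d-s-\sigma}L^\delta\big)^{1/2}.$$
Each term decays like a power of $R$, so Lemma \ref{lem-criterion} applies.
\end{proof}

\section{Multi-scale projection estimates}\label{sec-dim}

\subsection{Projections onto lines}

We need a version of Theorem \ref{thm-RW} in $\R^d$. The reduction to the plane by slicing and projecting is due to Cholak, Cs\"ornyei, Lutz, Lutz, Mayordomo and Stull \cite{CCLLMS24}. Cs\"ornyei and Stull \cite{CS26} discretized it for $\sigma>d-2$. We prove the form we use, for all $\sigma$.

Fix $S,\epsilon>0$, a dyadic scale $\rho$, and write $u=u_d(S,\sigma)$. Let $M_\epsilon(\lambda,c)$ be the largest value of $\lambda(\pi_c^{-1}A)$ over all unions $A$ of at most $\rho^{-u+\epsilon}$ dyadic $\rho$-intervals.

\begin{prop}\label{prop-proj}
There is $\eta=\eta(d,S,\sigma,\epsilon)>0$ such that the following holds for every $C$, once $\rho$ is small enough. Let $\lambda$ and $\tau$ be measures of mass at most $1$ on the balls $B(0,C)$ of $\R^d$ and $\R^{d-1}$, with
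$$\lambda(B(z,r))\leq\rho^{-\eta}r^S,\qquad\tau(B(c,r))\leq\rho^{-\eta}r^\sigma\qquad\text{for all $z$, $c$ and }r\geq\rho.$$
Then $\int M_\epsilon(\lambda,c)\,d\tau(c)\leq\rho^\eta$.
\end{prop}

\begin{proof}
Let $i=\lfloor\sigma\rfloor$, $j=d-2-i$, $\sigma'=\sigma-i$ and $S'=S-j$, so that $u=u_2(S',\sigma')$. There is nothing to prove if $S'\leq0$. If $S'\geq2$, we can lower $S$ without changing $u$. So assume $0<S'<2$.

\medskip
{\bf Step 1: $d=2$.} After an affine change of variables, the supports lie in the unit square and the unit interval. Suppose the conclusion fails. In each dyadic $\rho$-interval $J$ choose $c_J$, and a set $A_J$ as above, with $\lambda(\pi_{c_J}^{-1}A_J)\geq\frac12\sup_{c\in J}M_\epsilon(\lambda,c)$. Say that a $\rho$-square $p$ is \emph{related} to $J$ if it meets $\pi_{c_J}^{-1}A_J$. Related pairs have total $\lambda\times\tau$-measure at least $\rho^\eta/2$.

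By dyadic pigeonholing, there are families $\mathcal P$ and $\mathcal J$ on which $\lambda(p)$ and $\tau(J)$ are constant up to a factor $2$, and whose related pairs have measure at least $\rho^{2\eta}$. These families are $(\rho,S,O(\rho^{-3\eta}))$- and $(\rho,\sigma,O(\rho^{-3\eta}))$-sets. Moreover, $\gtrsim\rho^{2\eta}\#\mathcal P$ of the squares are each related to at least $M\gtrsim\rho^{2\eta}\#\mathcal J$ of the intervals.

Each related pair gives a tube that meets $p$, has slopes in $J$, and has intercepts within $O(\rho)$ of $A_J$. There are $O(\rho^{-u+\epsilon}\#\mathcal J)$ such tubes in all. For small $\eta$, this contradicts Theorem \ref{thm-RW} with $\epsilon/2$ in place of $\epsilon$.

\medskip
{\bf Step 2: random coordinates.} Let $d\geq3$. Choose a random orthonormal basis of $\R^d$. Its first vector is uniform in a small fixed cap about $(1,0,\dots,0)$, and the other vectors are uniform given the first. In the new coordinates $(1,c)$ is a multiple of some $(1,\tilde c)$. The multiple is bounded above and below, and $c\mapsto\tilde c$ is bi-Lipschitz. We rename $\tilde c$ as $c$, which affects only constants, and write
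$$z=(z_0,z_1,z_I,z_J),\qquad c=(c_1,c_I,c_J),\qquad z_I,c_I\in\R^i,\quad z_J,c_J\in\R^j.$$
Write $z\sim z'$ if $z_J$ and $z_J'$ lie in the same dyadic $\rho$-cube. Write $c\sim c'$ if $c_I$ and $c_I'$ do. Let $w$ run over the $O(\rho^{-i})$ centers of $\rho$-cubes in a fixed ball that contains every possible $c_I$. Set $p_w(z)=(z_0+z_I\cdot w,z_1)$ and
$$V(c)=\int_{c'\sim c}\frac{\rho^{-i}\,d\tau(c')}{(|c_1-c_1'|+\rho)^{\sigma'}},\qquad V_w(z)=\int_{z'\sim z}\frac{\rho^{-j}\,d\lambda(z')}{(|p_w(z-z')|+\rho)^{S'}}.$$

Fix $z,z'$ at distance $r\geq\rho$, and let $r'\geq\rho$. The probability that $z\sim z'$ and $|p_w(z-z')|\leq r'$ is $O((\rho/r)^j(r'/r)^2)$. This is a volume estimate: the normalized surface measure of a symmetric convex set on a sphere is at most its normalized volume in the ball. Likewise, for two slopes at distance $r$, the probability that $c\sim c'$ and $|c_1-c_1'|\leq r'$ is $O((\rho/r)^i(r'/r))$.

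Sum over dyadic $r'\lesssim r$, using $S'<2$ and $\sigma'<1$. The two kernels then have expectations $O((r+\rho)^{-S})$ and $O((r+\rho)^{-\sigma})$. So we can fix a basis for which
\begin{equation}\label{energies}
\int V\,d\tau+\rho^i\sum_w\int V_w\,d\lambda\leq\rho^{-3\eta}.
\end{equation}

\medskip
{\bf Step 3: slicing.} Discard those $c$ with $V(c)>\rho^{-5\eta}$. Let $\tau_w$ be what remains of $\tau$ in the class with center $w$. The image of $\rho^{-i}\tau_w$ under $c\mapsto c_1$ gives mass $O(\rho^{-5\eta}r^{\sigma'})$ to intervals of length $r\geq\rho$. In particular, $\tau_w$ has mass $O(\rho^{i-5\eta})$.

For each $w$, discard those $z$ with $V_w(z)>\rho^{-10\eta}$. Let $\lambda_{w,\zeta}$ be what remains of $\lambda$ in the class with center $\zeta\in\R^j$. The image of $\rho^{-j}\lambda_{w,\zeta}$ under $p_w$ gives mass $O(\rho^{-10\eta}r^{S'})$ to balls of radius $r\geq\rho$. By \eqref{energies}, the discarded pairs $(z,c)$ have total measure $O(\rho^{2\eta})$.

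For $z$ and $c$ in the classes of $\zeta$ and $w$,
$$\pi_c(z)=\pi_{c_1}(p_w(z))+\zeta\cdot c_J+O(\rho).$$
Let $\eta_0$ be the exponent from Step 1 for $(S',\sigma',\epsilon/2)$. Apply Step 1 to the two image measures, each multiplied by $\rho^{11\eta}$. This gives
$$\int M_\epsilon(\lambda_{w,\zeta},c)\,d\tau_w(c)\leq\rho^{i+j+\eta_0-22\eta}.$$
There are $O(\rho^{-i-j})$ pairs $(w,\zeta)$, so $\int M_\epsilon(\lambda,c)\,d\tau\lesssim\rho^{2\eta}+\rho^{\eta_0-22\eta}$. Take $\eta=\eta_0/24$.
\end{proof}

\begin{cor}\label{cor-proj}
There is $\eta=\eta(d,S,\sigma,\epsilon)>0$ such that the following holds for every $C$ and all large $\ell$. Let $z\in\R^d$ and $c\in\R^{d-1}$ be independent random vectors of length at most $C$. Then the event that
$$I([z]_m)\geq Sm-\eta\ell\quad\text{and}\quad I([c]_m)\geq\sigma m-\eta\ell\quad\text{for all }0\leq m\leq\ell,$$
while $I([\pi_c(z)]_\ell\mid c)\leq(u_d(S,\sigma)-\epsilon)\ell$, has probability at most $2^{-\eta\ell}$.
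\end{cor}

\begin{proof}
Restrict the laws of $z$ and $c$ to the sets where the displayed inequalities hold. For each $c$, at most $2^{(u-\epsilon)\ell}$ values of $[\pi_c(z)]_\ell$ have probability at least $2^{-(u-\epsilon)\ell}$. Apply Proposition \ref{prop-proj} with $\rho=2^{-\ell}$, halving $\eta$ to absorb constants.
\end{proof}

\subsection{A differential inequality}

\begin{prop}\label{prop-dim}
For every $v<u_d(s,\sigma)$ there is $\delta>0$ with the following property. If $(\mu,\nu)$ is admissible and one of the two measures is $\delta$-regular, then $\dH\Delta_y(\supp\mu)\geq v$ for some $y\in\supp\nu$.
\end{prop}

\begin{proof}
Suppose there are counterexamples with $\delta\to0$. We may assume that the regular measure is always $\nu$ or always $\mu$. Let $G$ be the set from Lemma \ref{lem-short} in the first case, and the second set from Lemma \ref{lem-long} in the second.

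\medskip
{\bf Step 1: the branching function.} Fix one counterexample. Regard $x,y$ as independent random points with laws $\mu,\nu$, and write $\Phi=\Phi(x,y)$. For integers $0\leq a\leq b$ define
$$h(a,b):=I\big([x]_a,[\Phi]_b\mid y\big).$$
For each $N$ we use \eqref{info-1} and \eqref{info-2}, conditionally on $y$ and with $\lambda=\sqrt N$, polynomially many times. By Borel--Cantelli, the resulting errors are almost surely $o(N)$, uniformly over all indices up to $N$. In particular, if two variables determine each other up to $O(1)$ choices once $y$ is given, then their informations given $y$ differ by $o(N)$.

The function $h$ is nondecreasing in each variable. Almost surely, for $a\leq a'$ and $b\leq b'\leq N$,
\begin{gather*}
h(a',b')-h(a,b)\leq d(a'-a)+(b'-b)+o(N),\\
h(a,b')-h(a,b)\leq h(0,b')-h(0,b)+o(N).
\end{gather*}
Also $h(b,b)\geq sb-O(1)$, by the Frostman condition. The lower local dimension of a measure is almost everywhere at most the Hausdorff dimension of its support. Hence $\liminf h(0,N)/N\leq v$ almost surely.

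Choose a point $(x,y)\in G$ at which these statements, and the almost sure statements of Steps 2 and 3, hold. By Arzel\`a--Ascoli, along some sequence of $N$ the functions $h(\lfloor aN\rfloor,\lfloor bN\rfloor)/N$ converge uniformly on the triangle $0\leq a\leq b\leq1$ to a Lipschitz function $H_\delta$ with $H_\delta(0,1)\leq v$. The Lipschitz constants are uniformly bounded. So along some sequence $\delta\to0$ the $H_\delta$ converge uniformly to a function $H$, nondecreasing in each variable. With $\varphi(b):=H(0,b)$, we have
\begin{gather}
\varphi(0)=0,\qquad\varphi(1)\leq v,\qquad H(b,b)\geq sb,\label{H1}\\
\varphi(b')-\varphi(b)\geq H(a,b')-H(a,b)\qquad(a\leq b\leq b').\label{H2}
\end{gather}
Put $u=u_d(s,\sigma)$; note that $u>v>0$. We shall show that $\varphi(1)\geq u$, which contradicts \eqref{H1}.

\medskip
{\bf Step 2: $\nu$ is regular.} Take integers $a,b,\ell$ with $\sqrt b\leq\ell\leq\min\{a,b-a\}$ and $\ell$ large. Put
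$$q=b-a,\qquad x'=[x]_a,\qquad y'=[y]_q,\qquad W=\big(x',y',[\Phi(x,y')]_b\big).$$
The level sets of $W$ are product sets, so $x$ and $y$ are independent given $W$. Let $\Pi$ be the orthogonal projection onto $(x'-y')^\perp$, which we identify with $\R^{d-1}$. Define the bounded vectors
$$z=\Big(2^b\big(\Phi(x,y')-[\Phi(x,y')]_b\big),\ 2^a\Pi(x-x')\Big),\qquad c=-2^{q+1}\Pi(y-y').$$
Given $W$, the first depends only on $x$ and the second only on $y$. Below, $g$ denotes functions of $(W,y)$. We have
\begin{align}
\Phi(x,y)&=\Phi(x,y')-2(x-x')\cdot(y-y')+g,\label{id1}\\
\Phi(x,y')&=|x'-y'|^2+2(x-x')\cdot(x'-y')+O(2^{-2a}).\label{id2}
\end{align}
By \eqref{id2}, $W$ determines the component of $x-x'$ along $x'-y'$ up to $O(2^{-b}+2^{-2a})=O(2^{-a-\ell})$. Then \eqref{id1} gives
\begin{equation}\label{id3}
2^b\Phi=\pi_c(z)+g+O(2^{-\ell}).
\end{equation}

Fix $y$, and let $0\leq m\leq\ell$. By \eqref{id1}--\eqref{id3}, the pairs $(W,[z]_m)$ and $([x]_{a+m},[\Phi]_{b+m})$ determine each other up to $O(1)$ choices. So do $(W,[\pi_c(z)]_\ell)$ and $([x]_a,[\Phi]_{b+\ell})$. Thus, almost surely, for $b+\ell\leq N$,
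\begin{align}
I([z]_m\mid W)&=h(a+m,b+m)-h(a,b)+o(N),\label{Iz}\\
I([\pi_c(z)]_\ell\mid W,y)&=h(a,b+\ell)-h(a,b)+o(N).\label{Ipi}
\end{align}
The angle between $x'-y'$ and $x-y$ is $O(2^{-\ell})$. So the pins in $Q_q(y)$ that share the value $[c]_m$ with $y$ lie in $T^N_{q+m,q}(x,y)$. By Lemma \ref{lem-short}, on $G$ we have
\begin{equation}\label{Ic}
I([c]_m\mid W)\geq\sigma m-2\delta N.
\end{equation}

Apply Corollary \ref{cor-proj} conditionally on $W$. There are $O(\ell^4)$ pairs $(a,b)$ for each $\ell$. So almost surely, for each rational $S$ and $\epsilon$, the event in that corollary occurs for only finitely many triples $(a,b,\ell)$.

Now use \eqref{Iz}--\eqref{Ic}, and let first $N\to\infty$ and then $\delta\to0$. We find the following for all real $a,b,\ell$ with $0<\ell<\min\{a,b-a,1-b\}$. If
\begin{equation}\label{window}
H(a+m,b+m)-H(a,b)>Sm-\eta\ell\quad\text{for all }m\in[0,\ell],
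\end{equation}
where $\eta=\eta(d,S,\sigma,\epsilon)$, then
$$H(a,b+\ell)-H(a,b)\geq(u_d(S,\sigma)-\epsilon)\ell.$$
At an interior point where $H$ is differentiable, \eqref{window} holds for each $S<\partial_aH+\partial_bH$ and all small $\ell$. Since $u_d(\cdot,\sigma)$ is continuous and $u_d(0,\sigma)\leq0$, this proves \eqref{PDI}.

We claim that $\varphi'(b)\geq u$ for a.e.\ $b$ with $\varphi(b)<ub$. For such $b$, \eqref{H1} gives
$$\int_0^b\partial_aH(a,b)\,da=H(b,b)-\varphi(b)>(s-u)b.$$
By Rademacher's and Fubini's theorems, there is a point of differentiability $(a,b)$ at which $\alpha:=\partial_aH>s-u$. Let $\beta=\partial_bH$ at this point. The definition of $u$ gives
$$\alpha+\sigma-d+2>u,\qquad\alpha+\lceil\sigma\rceil-d+1>0.$$
If $\beta<u$, then all three terms in $u_d(\alpha+\beta,\sigma)$ exceed $\beta$, contrary to \eqref{PDI}. So $\varphi'(b)\geq\beta\geq u$ by \eqref{H2}, as claimed. Integrating from the last point where $\varphi(b)\geq ub$, we get $\varphi(1)\geq u$.

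\medskip
{\bf Step 3: $\mu$ is regular.} For a large integer $b$, condition on $W=[x]_b$. Let $z=2^b(x-W)$, and write $W-y=w_1(1,c)$, where $w_1$ is bounded above and below. Then
$$2^b\Phi=2w_1\pi_c(z)+g+O(2^{-b}).$$
So, almost surely, $I([\pi_c(z)]_b\mid W,y)=h(b,2b)-h(b,b)+o(N)$ for $2b\leq N$. For $0\leq m\leq b$, the Frostman condition and \eqref{lower-mass} give
$$I([z]_m\mid W)\geq sm-\delta N-o(N).$$
On $G$, Lemma \ref{lem-long} gives $I([c]_m\mid W)\geq\sigma m-O(1)$.

Apply Corollary \ref{cor-proj} with $S=s$ and $\ell=b$, and pass to the limit as in Step 2. We obtain $H(b,2b)-H(b,b)\geq ub$ for real $0<b\leq1/2$. By \eqref{H2}, $\varphi(2b)-\varphi(b)\geq ub$. Summing over $b=\frac12,\frac14,\dots$ gives $\varphi(1)\geq u$.
\end{proof}

\section{Proofs of the main theorems}\label{sec-proof}

\subsection{Proof of Theorem \ref{thm-main}}

For $2\leq k\leq d$, choose a non-integer $\sigma_k$ slightly smaller than $\min\{t,k-1\}$. Then choose $s'$ slightly smaller than $s$ and greater than every $\sigma_k$. Given $\delta>0$, take a Frostman measure $\mu$ on $E$ of dimension $s'$, and a Frostman measure $\nu$ on $F$ of dimension greater than every $\sigma_k$, such that one of them is $\delta$-regular.

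Let $V$ be an affine subspace of least dimension $k$ that has positive measure for both $\mu$ and $\nu$. Possibly $V=\R^d$, and $k\geq1$ because there are no atoms. Restrict both measures to $V$, and then to two small balls about distinct points of their supports. Normalize, and apply a similarity. If $k\geq2$, this produces an admissible pair in $\R^k$ with parameters $(s',\sigma_k)$.

For (i), note that $s>d/2\geq1$. So we may assume $s'>1$, which forces $k\geq2$. Moreover
$$s+\min\{t,k-1\}-k\geq\min\{s+t-d,\ s-1\}>0.$$
So we may assume $s'+\sigma_k>k$ for each $k$. For $\delta$ small enough, Proposition \ref{prop-nu} or Proposition \ref{prop-mu} gives a pin $y\in F$ with $|\Delta_y(E)|>0$.

Under \eqref{gap} the same argument works. In that case $s>1$ again, $\mu$ can be chosen $\delta$-regular for any $\delta>\dim_PE-s'$, and Proposition \ref{prop-mu} applies.

For (ii), observe that $u_d(s,t)\leq\min\{1,s\}$. If $k=1$, then $\dH\Delta_y(E)\geq s'$ for every $y\in V\cap F$, which suffices. If $k\geq2$, then
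$$u_k(s,\min\{t,k-1\})\geq u_d(s,t).$$
This is clear for $t\leq k-1$, and otherwise the left side equals $\min\{1,s\}$. The function $u_k$ is continuous from the left in both variables. So for any $v<u_d(s,t)$ we can arrange that $v<u_k(s',\sigma_k)$ for each $k$. For $\delta$ small enough, Proposition \ref{prop-dim} gives $y\in F$ with $\dH\Delta_y(E)\geq v$. \qed

\subsection{Proof of Theorem \ref{thm-sharp}}

We build examples for linear projections, and transfer them by placing the pins on a hyperplane. The digit sets below are multi-scale relatives of the almost Ahlfors regular examples of Orponen and Ren \cite{OR24}.

Let $N_i=i!$, $P_i=(i-2)!$ and $h_i=(i-3)!$. For $\alpha\in[0,1]$ and $i\geq4$, put $J_{i,\alpha}=\{n\in\N:(n\bmod P_i)<\alpha P_i-h_i\}$, and define
$$S_\alpha=\bigcup_{i\geq4}J_{i,\alpha}\cap(N_{i-1},N_i-2N_{i-1}],\qquad S'_\alpha=\bigcup_{i=4,8,\dots}J_{i,\alpha}\cap(N_{i-4},N_i].$$
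Let $A_\alpha$ be the set of sums $\sum_{n\in S_\alpha}\varepsilon_n2^{-n}$ with $\varepsilon_n\in\{0,1\}$, and define $A'_\alpha$ from $S'_\alpha$ in the same way.

Each of $\log N_i$, $h_i$, $P_i$, $N_{i-1}$, $N_i$ is negligible compared with the next. Hence $S_\alpha$ has density $\alpha$ and $S'_\alpha$ has lower density $\alpha$. It follows that $\dH A'_\alpha=\alpha$, and that products of sets $A_\alpha$ and intervals are regular, with the dimensions of the factors adding up.

\begin{lem}\label{lem-digits}
Let $\alpha\geq0$, $\beta>0$ and $\alpha+\beta\leq1$. The set $A_{\alpha+\beta}+cA_\alpha$ has measure zero for $c\in A_\beta$. It has Hausdorff dimension at most $\alpha+\beta$ for $c\in A'_\beta$.
\end{lem}

\begin{proof}
Take $a_0\in A_{\alpha+\beta}$ and $a_1\in A_\alpha$. Multiplying out without carrying, write $a_0+ca_1=\sum m_n2^{-n}$ with integers $0\leq m_n\leq n$.

Let $c\in A_\beta$. We check that $m_n=0$ for $N_i-h_i<n<N_i$. The number $a_0$ has no digit there. Suppose $n=n_1+n_2$ with $n_1\in S_\alpha$ and $n_2\in S_\beta$. If both exceed $N_{i-1}$, then $(n\bmod P_i)<P_i-2h_i$. Otherwise $n\leq N_i-N_{i-1}$. Both are impossible. So the set lies within $O(N_i2^{-N_i})$ of $2^{h_i-N_i}\Z$, and its measure is $O(N_i2^{-h_i})$. This tends to zero.

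Let $c\in A'_\beta$, and let $i$ be a large multiple of $4$. Every element of $S'_\beta$ up to $N_i$ has residue less than $\beta P_i$ modulo $P_i$. Fix the first $N_{i-1}$ digits of $a_0$ and $a_1$, in at most $4^{N_{i-1}}$ ways, and subtract their contribution. In what remains, $m_n$ vanishes for $n<N_i$ unless $(n\bmod P_i)<(\alpha+\beta)P_i$. So each of the $N_i/P_i$ periods contributes $O(N_i2^{(\alpha+\beta)P_i})$ possible values. Therefore the set is covered by $2^{(\alpha+\beta+o(1))N_i}$ intervals of length $2^{-N_i}$.
\end{proof}

Since $t\leq d/2\leq d-1$, we can write $t=k+\beta$ with $0<\beta\leq1$ and $0\leq k\leq d-2$. Let $j=d-2-k$ and $S=s-j$. Then $S+\beta\leq2$ and $u_d(s,t)=\min\{(S+\beta)/2,S\}$. Define
$$Z=\begin{cases}A_{(S+\beta)/2}\times A_{(S-\beta)/2}\times\{0\}^k\times[0,1]^j,&S\geq\beta,\\A_S\times\{0\}^{k+1}\times[0,1]^j,&0\leq S<\beta,\\\{0\}^{k+2}\times(A_{s/j})^j,&S<0,\end{cases}$$
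and
$$\Theta=A_\beta\times[0,1]^k\times\{0\}^j,\qquad\Theta'=A'_\beta\times[0,1]^k\times\{0\}^j.$$
The sets $Z$ and $\Theta$ are regular, of dimensions $s$ and $t$, and $\dH\Theta'=t$. We have $|\pi_c(Z)|=0$ for $c\in\Theta$, and $\dH\pi_c(Z)\leq\max\{u_d(s,t),0\}$ for $c\in\Theta'$. In the first case this is Lemma \ref{lem-digits}. In the other two cases $\pi_c(Z)$ is $A_S$ or a point.

The map $\Psi(x)=(|x|^2,-2x_1,\dots,-2x_{d-1})$ is a diffeomorphism from $\{x_d>0\}$ onto $\{z:4z_0>z_1^2+\dots+z_{d-1}^2\}$. Translate $Z$ in the $z_0$ direction into this region, and let $E\subset\{x_d>0\}$ be its preimage. Then $E$ is compact and regular of dimension $s$, and
$$|x-(c,0)|^2=\pi_c(\Psi(x))+|c|^2.$$
The pin sets $\Theta\times\{0\}$ and $\Theta'\times\{0\}$ now give (i) and (ii). \qed

\end{document}
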